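\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\newcommand{\kk}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bD}{\mathbb D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sV}{\mathcal V}
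\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\pH}{{}^p\mathcal H}
\newcommand{\pD}{{}^pD}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\re}{Re}

\title[Linearity and propagation in arbitrary characteristic]{Mellin transformation, linearity, and propagation in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{semi-abelian variety, compact complex torus, perverse sheaf, Mellin transformation, cohomology jump loci, propagation property, Alexander module}
\subjclass[2020]{32S60, 14F17, 14K12, 55N25}

\begin{document}

\begin{abstract}
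Let $G$ be a complex semi-abelian variety or a compact complex torus. We show that the cohomology jump loci of a constructible complex on $G$ are finite unions of linear subvarieties, over a coefficient field of any characteristic. All associated primes of the cohomology of the Mellin transform are linear as well, and this holds over the integers. We deduce the propagation package, with sharp codimension bounds, for perverse sheaves over any field, and we show that these bounds characterize perverse sheaves. The proof is topological: a valuation on a component of a jump locus gives a map to the circle, which is studied through vanishing cycles.

As an application, the cohomology jump loci in positive characteristic of a smooth quasi-projective variety, or of a compact K\"ahler manifold, are finite unions of torsion translated subtori, in every degree.
\end{abstract}

\maketitle
\tableofcontents

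\section{Introduction}

With complex coefficients, the cohomology jump loci of a quasi-projective or compact K\"ahler manifold are finite unions of torsion translated subtori \cite{GrL,Sim,Ara,BW15,Wa}. Torsion in the homology of abelian covers is governed instead by the jump loci in positive characteristic, about which much less is known; see the discussion in \cite[Section 1]{DS}. The known proofs of the structure theorem use Hodge theory, $\mathcal D$-modules or $\ell$-adic characters, and they need coefficients of characteristic zero.

The Albanese map turns this into a problem on constructible complexes on a semi-abelian variety or a compact complex torus. On an affine torus, Liu-Maxim-Wang \cite[Theorem 1.2]{LMW18} showed that the jump loci of a perverse sheaf over any field satisfy a list of properties, which they called the \emph{propagation package}. Their later extension to semi-abelian varieties \cite{LMW21} has refined codimension bounds and a converse, but these are proved over $\bC$ and rest on the structure theorem. In this paper we prove the structure theorem for arbitrary coefficients, and with it the whole package.

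\subsection{Constructible complexes and linearity}
Throughout, $G$ is either a complex semi-abelian variety or a compact complex torus. Constructibility is algebraic in the first case and analytic in the second. A \emph{subgroup} of $G$ will always mean a closed connected algebraic, respectively complex analytic, subgroup. Subgroups and quotients of $G$ are of the same type as $G$. Each subgroup $H$ is an extension of a compact complex torus, whose dimension we denote by $g(H)$, by an affine torus. Set $\Lambda_H=\pi_1(H)$. This is a direct summand of $\Lambda_G$ of rank $\dim H+g(H)$, with quotient $\Lambda_{G/H}$.

Let $R$ be a commutative noetherian ring of finite global dimension, e.g., $\bZ$ or a field. Set $\Gamma_G=R[\Lambda_G]$, and let $\sL_G$ be the tautological rank-one $\Gamma_G$-local system on $G$. The \emph{Mellin transforms} \cite{GL} of $\sF\in D^b_c(G,R)$ are
$$\sM_*(\sF)=R\Gamma(G,\sF\otimes_R\sL_G),\qquad \sM_!(\sF)=R\Gamma_c(G,\sF\otimes_R\sL_G).$$
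Tensor products of complexes are derived. A prime $\fp\in\spec\Gamma_G$ defines a rank-one local system $L_\fp$ over its residue field $\kappa(\fp)$, and the \emph{cohomology jump loci} of $\sF$ are
$$\sV^i_k(G,\sF)=\{\fp\in\spec\Gamma_G\mid \dim_{\kappa(\fp)} H^i(G,\sF\otimes_R L_\fp)\geq k\},\qquad \sV^i=\sV^i_1 .$$
When $R=\kk$ is an algebraically closed field, we regard them as subvarieties of $\Char(G)=\Hom(\Lambda_G,\kk^*)$.

\begin{defn}
A prime $\fp\subset\Gamma_G$ is \emph{linear} if $\fp=\fq\,\Gamma_G$ for a subgroup $H$ and a prime $\fq\subset\Gamma_H$ such that $\kappa(\fq)$ is finite over $\kappa(\fq\cap R)$. Over an algebraically closed field, these are the ideals of the \emph{linear subvarieties} $\rho\cdot\Char(G/H)$, with $\rho\in\Char(G)$.
\end{defn}

\begin{theorem}\label{linear}
For any $\sF\in D^b_c(G,R)$ and any $i,k$, the following hold.
\begin{enumerate}[(i)]
\item The generic point of each irreducible component of $\sV^i_k(G,\sF)$ is linear. In particular, over an algebraically closed field of any characteristic, $\sV^i_k(G,\sF)$ is a finite union of linear subvarieties. The same is true for cohomology with compact supports.
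\item Every associated prime, minimal or embedded, of the $\Gamma_G$-modules $H^i(\sM_*(\sF))$ and $H^i(\sM_!(\sF))$ is linear.
\end{enumerate}
\end{theorem}

\begin{rmk}
Over $\bC$, part (i) is due to Schnell \cite{Sch} for abelian varieties; for semi-abelian varieties see Budur-Wang \cite{BW20} and \cite{LMW21}. For $\ell$-adic sheaves, linearity was obtained by Gabber-Loeser \cite{GL} on affine tori, and by Esnault-Kerz \cite{EK} and N.~Li \cite{Li} for arithmetic complexes. These results all have coefficients of characteristic zero. We are not aware of an earlier statement covering embedded primes or integer coefficients.
\end{rmk}

\subsection{Perverse sheaves}
Let $\kk$ be an algebraically closed field. Following \cite{LMW21}, for a finite union $Z\subset\Char(G)$ of linear subvarieties we set
$$\codim_a Z=\min g(H),\qquad \codim_{sa}Z=\min\dim H,$$
the minima being taken over the linear subvarieties $\rho\cdot\Char(G/H)\subset Z$. They are attained on irreducible components of $Z$, and are $\infty$ if $Z=\emptyset$. The ordinary codimension of $\rho\cdot\Char(G/H)$ is $\dim H+g(H)$.

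\begin{theorem}\label{package}
Let $\kk$ be algebraically closed, of any characteristic. Let $\sP\in\Perv(G,\kk)$ be non-zero, and write $\sV^i=\sV^i(G,\sP)$.
\begin{enumerate}[(i)]
\item \emph{Propagation property:} $\sV^0\neq\emptyset$, and
$$\sV^{-\dim G}\subseteq\cdots\subseteq\sV^{-1}\subseteq\sV^0\supseteq\sV^1\supseteq\cdots\supseteq\sV^{g(G)}.$$
\item \emph{Codimension lower bound:} for $i\geq0$,
$$\codim_a\sV^i\geq i,\qquad\codim_{sa}\sV^{-i}\geq i.$$
In particular, $\codim\sV^i\geq2|i|$ for all $i$ if $G$ is compact.
\item An irreducible component $\rho\cdot\Char(G/H)$ of $\sV^0$ lies in $\sV^i$ if and only if $-\dim H\leq i\leq g(H)$. It is then a component of $\sV^i$.
\item If $d=\codim_{sa}\sV^0$ and $e=\codim_a\sV^0$, then
$$\sV^{-d-1}\neq\sV^{-d}=\cdots=\sV^0=\cdots=\sV^e\neq\sV^{e+1}.$$
If moreover $\codim_{sa}\sV^{-k}>k$ for all $k>d$, then $\dim H=d$ for every component of $\sV^0$.
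\item \emph{Generic vanishing:} $H^i(G,\sP\otimes L_\rho)=0$ for all $i\neq0$ when $\rho$ lies outside a finite union of proper linear subvarieties.
\item \emph{Signed Euler characteristic property:} $\chi(G,\sP)\geq0$, with equality if and only if $\sV^0\neq\Char(G)$.
\item If $\sP$ is simple, then $\sV^0$ is a single linear subvariety $\rho\cdot\Char(G/H)$, and $\sP\otimes L_\rho\cong q^*\sP'[\dim H]$, where $q:G\to G/H$ is the quotient map and $\sP'$ is a simple perverse sheaf with $\chi(G/H,\sP')>0$.
\end{enumerate}
\end{theorem}

Jump loci commute with field extensions, so for $G=(\bC^*)^N$ this contains \cite[Theorem 1.2]{LMW18}. The bounds in (ii) are sharp by (iii). They also characterize perverse sheaves.

\begin{theorem}\label{char}
Let $\kk$ be algebraically closed, of any characteristic, and let $\sF\in D^b_c(G,\kk)$ be non-zero. Then
\begin{align*}
\max\{j\mid\pH^j(\sF)\neq0\}&=\max_i\,\big(i-\codim_a\sV^i(G,\sF)\big),\\
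\min\{j\mid\pH^j(\sF)\neq0\}&=\min_i\,\big(i+\codim_{sa}\sV^i(G,\sF)\big).
\end{align*}
In particular, $\sF$ is perverse if and only if it satisfies the bounds of Theorem \ref{package}(ii).
\end{theorem}

\begin{rmk}
For $\kk=\bC$ and $G$ algebraic, results of this form are proved in \cite{LMW21}, after \cite{GL,KW,Sch}. Over an arbitrary field, generic vanishing on some Zariski open set, and hence (vi), is known from \cite{BSS,LMW19}, and we use it. The inclusions in (i) are obtained for semi-abelian varieties in \cite[Section 4]{LMW21}. On compact tori, Bhatt-Schnell-Scholze \cite{BSS} proved $\codim\sV^i\geq|i|$ over any field. Recently, Roy Choudhury-Shuddhodan \cite{RS} improved this to $2|i|$ for abelian varieties and finite coefficient fields, by bounding Betti numbers along a tower of isogenies. Our argument recovers this bound on the character variety and also determines the shape of the loci. Their results over a base field of positive characteristic are outside our scope.
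\end{rmk}

\subsection{Quasi-projective and K\"ahler manifolds}
For a space $X$, let $\sV^i_k(X,\kk)$ be the set of $\rho\in\Hom(\pi_1(X),\kk^*)$ with $\dim H^i(X,L_\rho)\geq k$.

\begin{theorem}\label{manifold}
Let $X$ be a connected smooth complex quasi-projective variety or a connected compact K\"ahler manifold.
\begin{enumerate}[(i)]
\item If $\kk$ is algebraically closed of characteristic $p>0$, then each $\sV^i_k(X,\kk)$ is a finite union of torsion translates of subtori of the form $\alb^*\Char(\Alb(X)/H)$.
\item Let $\widetilde X\to X$ be the maximal free abelian cover. All associated primes of the integral Alexander modules $H_i(\widetilde X,\bZ)$ are linear primes of $\bZ[\Lambda_{\Alb(X)}]$.
\end{enumerate}
\end{theorem}

In degree one, (i) is due to Delzant \cite{Del} for K\"ahler groups; see Li-Liu \cite{LL} for results on quasi-projective varieties in that degree.

The main ingredient in all of these theorems is Theorem \ref{valuation}. It computes the cohomology of $\sF\otimes L_\rho$, for a character $\rho$ with values in a discretely valued field, as an Euler characteristic on a quotient of $G$ determined by the valuation of $\rho$. Euler characteristics are unchanged by rank-one twists, so the jump loci are invariant under a subtorus. Valuations were applied to jump loci by Delzant \cite{Del} and, through Novikov homology, by Papadima-Suciu \cite{PS}. Circle-valued Morse theory on semi-abelian varieties was used in \cite{LMWt} for constant coefficients on smooth subvarieties and generic classes. The new point is that, after passing to the quotient, it applies to \emph{every} integral class and every perverse sheaf.

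\subsection{Summary}
Section \ref{alg} contains the commutative algebra. In Section \ref{val} we prove Theorem \ref{valuation}, and in Section \ref{lin} we deduce Theorem \ref{linear}. Theorems \ref{package} and \ref{char} are proved in Section \ref{perv}. Section \ref{app} contains the proof of Theorem \ref{manifold}, two further applications and an example.

\section{Cohomology jump loci of a perfect complex}\label{alg}

For a perfect complex $C$ over a noetherian ring $\Gamma$, let $\sV^i(C)$ be the closed set of primes $\fp$ with $H^i(C\otimes\kappa(\fp))\neq0$. The localization $C_\fp$ is represented by a minimal complex of free modules, whose term of degree $i$ is non-zero exactly when $\fp\in\sV^i(C)$. The first lemma is a variant of \cite[Section 2]{LMW21}.

\begin{lemma}\label{algebra}
Let $C$ be a perfect complex over a regular noetherian domain $\Gamma$.
\begin{enumerate}[(i)]
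\item If $\codim\sV^i(C)\geq|i|$ for all $i$, then $\sV^{i-1}(C)\subseteq\sV^i(C)$ for $i\leq0$, and $\sV^{i+1}(C)\subseteq\sV^i(C)$ for $i\geq0$.
\item Let $\fp$ be a minimal prime of the support of $C$, of height $c$. If all $i$ with $\fp\in\sV^i(C)$ lie in an interval $[e-c,e]$, then $\fp\in\sV^i(C)$ for every $i$ in that interval.
\end{enumerate}
\end{lemma}

\begin{proof}
For a prime $\fp$ of height $c$, the Koszul resolution gives $R\Hom(\kappa(\fp),C_\fp)\cong C\otimes\kappa(\fp)[-c]$. Hence, if $H^j(C)_\fp$ is the lowest non-zero cohomology module of $C_\fp$, then
\begin{equation}\label{depth}
\fp\text{ is associated to }H^j(C)\ \Longrightarrow\ \fp\in\sV^{j-c}(C).
\end{equation}

(i) Suppose that the lowest non-zero $H^j(C)$ has $j<0$, and let $\fp$ be an associated prime of it, of height $c$. Then (\ref{depth}) gives $c\geq\codim\sV^{j-c}(C)\geq c-j$, which is absurd. So $C$ is exact in negative degrees. Let $i\leq0$ and $\fp\notin\sV^i(C)$. The minimal complex at $\fp$ vanishes in degree $i$, so its part in degrees $<i$ is a direct summand. This summand is bounded, minimal and exact, hence zero. Thus $\fp\notin\sV^{i-1}(C)$. For $i\geq0$, apply this to $R\Hom(C,\Gamma)$.

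(ii) The cohomology of $C_\fp$ has finite length. Its lowest degree is at least $e$ by (\ref{depth}), and its highest degree is at most $e$ by Nakayama's lemma. So $C_\fp\cong N[-e]$ with $N\neq0$ of finite length. Such a module has projective dimension $c$.
\end{proof}

\begin{lemma}\label{koszul}
Let $C$ be a perfect complex over a noetherian ring, let $\fp$ be an associated prime of $H^i(C)$, and let $x\in\fp$. For $N\gg0$, the prime $\fp$ is associated to $H^i(\Cone(x^N:C\to C))$.
\end{lemma}

\begin{proof}
Localize at $\fp$, and choose $0\neq z\in H^i(C)$ with $\fp z=0$. By Krull's intersection theorem, $z\notin x^NH^i(C)$ for $N\gg0$. The quotient $H^i(C)/x^NH^i(C)$ embeds in $H^i$ of the cone.
\end{proof}

\section{Mellin transformation and valuations}\label{val}

\subsection{Standard facts}
We use the formalism of constructible and perverse sheaves over noetherian rings of finite global dimension \cite{KS,Schu,MS}. Let $q:G\to G/H$ be a quotient map. The functors $Rq_*$ and $Rq_!$ preserve constructibility. They commute with extension of scalars, and with twists by rank-one local systems coming from $G/H$. In particular, $\sM_*(\sF)$ is a perfect complex and
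$$\sM_*(\sF)\otimes\kappa(\fp)\cong R\Gamma(G,\sF\otimes L_\fp),$$
and similarly for $\sM_!$. So the jump loci are closed, and $\chi(G,\sF\otimes L_\fp)$ is independent of $\fp$ when $R$ is a field.

Over a field, Verdier duality identifies $H^i_c(G,\sF\otimes L_\rho)$ with the dual of $H^{-i}(G,\bD\sF\otimes L_{\rho^{-1}})$. We also have
\begin{equation}\label{amp}
Rq_*\big(\pD^{[a,b]}\big)\subset\pD^{[a-\dim H,\ b+g(H)]}.
\end{equation}
Indeed, the fibers of $q$ have dimension $\dim H$, and $q$ is an affine map followed by a proper map with fibers of dimension $g(H)$; see \cite[4.1.1, 4.2.4]{BBD}. Finally, we recall the generic vanishing theorem.

\begin{theorem}[\cite{LMW19}, {\cite[Theorem 1.1]{BSS}}]\label{GV}
Let $\kk$ be any field and $\sP\in\Perv(G,\kk)$. For $i\neq0$, the closed set $\sV^i(G,\sP)$ is a proper subset of $\spec\Gamma_G$.
\end{theorem}

\subsection{Invariant one-forms}
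Fix a finite Whitney stratification of $G$, algebraic or complex analytic according to the case. For an invariant holomorphic one-form $\omega$, let $Z(\omega)$ be the set of points $x$ at which $\omega$ vanishes on the tangent space of the stratum through $x$. It is the intersection of the graph of $\omega$ with the union of the conormal bundles of the strata, so it is a closed subvariety. The next lemma is a familiar observation from the study of Gauss maps; compare \cite{Wei}.

\begin{lemma}\label{finite}
If $\omega|_H\neq0$ for every non-zero subgroup $H$, then $Z(\omega)$ is finite.
\end{lemma}

\begin{proof}
Otherwise $Z(\omega)$ has an irreducible component $Y$ of positive dimension. A dense open subset of $Y$ lies in one stratum, so $\omega$ restricts to zero on $Y_{\rm reg}$. Let $W_k$ be the closure of the image of
$$\sigma_k:Y^{2k}\to G,\qquad (y_1,\dots,y_{2k})\mapsto y_1-y_2+\dots+y_{2k-1}-y_{2k}.$$
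The $W_k$ are irreducible subvarieties with $W_k\subset W_{k+1}$, $-W_k=W_k$ and $W_k+W_l\subset W_{k+l}$. So for large $k$ they are equal to a non-zero subgroup $H$. By invariance, $\sigma_k^*\omega=\sum\pm\,\mathrm{pr}_j^*\omega=0$ on $Y_{\rm reg}^{2k}$. Since $\sigma_k$ is generically a submersion onto $H$, we get $\omega|_H=0$, a contradiction.
\end{proof}

Call a homomorphism $\xi:\Lambda_G\to\bZ$ \emph{non-degenerate} if $\xi(\Lambda_H)\neq0$ for every non-zero subgroup $H$. Assume that $G\neq0$ and fix such a $\xi$. The maximal affine torus $T\subset G$ then has dimension at most one, since a primitive element of $\Lambda_T\cap\ker\xi$ would define a subtorus on which $\xi$ vanishes.

Let $G_c$ be the maximal compact subgroup of the real Lie group $G$. If $T=0$, then $G=G_c$. If $T=\bC^*$, then $G=G_c\times\bR_{>0}$ with $\bR_{>0}\subset T$, and we let $h:G\to\bR$ be the logarithm of the second projection. In both cases, let
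$$\theta:G\to G_c\to S^1=\bR/\bZ$$
be the homomorphism inducing $\xi$. There are unique invariant holomorphic forms $\omega$ and, if $T=\bC^*$, $\eta$, with
$$d\theta=\re\omega,\qquad dh=\re\eta.$$
If $\omega|_H=0$, then $\theta$ is constant on $H$ and $\xi(\Lambda_H)=0$. So $Z(\omega)$ is finite by Lemma \ref{finite}.

\begin{lemma}\label{infinity}
Assume that $T=\bC^*$. There is a constant $c$ such that the proper map $(\theta,h):G\to S^1\times\bR$ is a submersion on every stratum over $\{|h|>c\}$.
\end{lemma}

\begin{proof}
Compactify the $\bC^*$-bundle $G\to G/T$ to a $\mathbb P^1$-bundle $\overline G$. We have $\omega|_T=\frac{e}{2\pi i}\frac{dz}z$ and $\eta|_T=\frac{dz}z$, where $e\neq0$ is the value of $\xi$ on the generator of $\Lambda_T$. Hence, near a boundary point of $\overline G$ and for a local equation $w=z^{\pm1}$ of the boundary,
$$a\omega+b\eta=\pm\Big(\frac{ae}{2\pi i}+b\Big)\frac{dw}w+(\text{holomorphic form}).$$
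The residue is non-zero for every $(a,b)\in\bR^2\setminus\{0\}$.

For a stratum $S$, consider the semi-algebraic set of triples $(x,a,b)$ with $x\in S$, $(a,b)\in\bR^2$, $a^2+b^2=1$, and $(a\omega+b\eta)|_{T_xS}=0$. Its projection to $S$ is the critical locus of $(\theta,h)|_S$. If $h$ is unbounded on this locus, the curve selection lemma gives a real analytic arc $(\gamma(t),a(t),b(t))$, $0\leq t<\varepsilon$, which lies in the set for $t>0$ and has $\gamma(0)\in\overline G\setminus G$. Write $w(\gamma(t))=t^ku(t)$ with $k\geq1$ and $u(0)\neq0$. Since $\gamma'(t)$ is tangent to $S$,
$$0=(a(t)\omega+b(t)\eta)(\gamma'(t))=\pm\Big(\frac{a(0)e}{2\pi i}+b(0)\Big)\frac kt+O(1),$$
which is impossible.
\end{proof}

\subsection{Characters with values in a discretely valued field}
Let $\sO$ be a discrete valuation ring, with uniformizer $\varpi$, residue field $\kappa$, fraction field $\LL$ and valuation $v:\LL^*\to\bZ$. For $\xi:\Lambda_G\to\bZ$, let $L_\xi$ be the $\LL$-local system with monodromy $\lambda\mapsto\varpi^{\xi(\lambda)}$.

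\begin{prop}\label{novikov}
Let $\xi$ be non-degenerate and let $\sQ\in D^b_c(G,\sO)$. If $\overline\sQ:=\sQ\otimes_\sO\kappa$ lies in $\pD^{[a,b]}(G,\kappa)$, then $H^i(G,\sQ\otimes_\sO L_\xi)=0$ for $i\notin[a,b]$.
\end{prop}

\begin{proof}
We may assume $G\neq0$. Choose a Whitney stratification adapted to $\sQ$, and keep the above notation. We have $L_\xi=\theta^*L$ for a rank-one $\LL$-local system $L$ on $S^1$.

\emph{Step 1: reduction to the circle.} If $T=0$, set $\sE=R\theta_*\sQ$. If $T=\bC^*$, set $\sE'=R(\theta,h)_*\sQ$. By Lemma \ref{infinity} and Thom's first isotopy lemma, $\sE'$ has locally constant cohomology over $\{|h|>c\}$. In this case let $I=[-c-1,c+1]$, and let $\sE$ be the direct image on $S^1$ of $\sE'|_{S^1\times I}$. In both cases $\sE$ is $\bR$-constructible, and
$$R\Gamma(G,\sQ\otimes L_\xi)\cong R\Gamma(S^1,\sE\otimes L).$$
Since the maps involved are proper, the same construction applied to $\overline\sQ$ yields $\overline\sE=\sE\otimes\kappa$ and $\overline{\sE'}=\sE'\otimes\kappa$.

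\emph{Step 2: the Morse groups.} For $s\in S^1$, let $\mu_s=(R\Gamma_{[s,s+\varepsilon)}\overline\sE)_s$, the local cohomology being taken on $(s-\varepsilon,s+\varepsilon)$. We claim that $\mu_s$ has cohomology only in degrees $[a,b]$.

The restriction of $R\Gamma_{\{\theta\geq s\}}\overline\sQ$ to $\theta^{-1}(s)$ is supported on the stratified critical points of $\theta$, that is, on the finite set $Z(\omega)\cap\theta^{-1}(s)$. When $T=\bC^*$, these points lie in $\{|h|\leq c\}$. In that case the complex $R\Gamma_{\{\theta\geq s\}}(\overline{\sE'}|_{S^1\times I})$ vanishes at the points of $\{s\}\times I$ with $|h|>c$, by local constancy, so the two ends of $I$ contribute nothing. Proper base change therefore gives, in both cases,
$$\mu_s\cong\bigoplus_{x\in Z(\omega)\cap\theta^{-1}(s)}\big(R\Gamma_{\{\re f_x\geq0\}}\overline\sQ\big)_x ,$$
where $f_x$ is the local primitive of $\omega$ with $f_x(x)=0$. The summand at $x$ is the stalk of the perverse vanishing cycle complex ${}^p\varphi_{f_x}\overline\sQ$, and the functor ${}^p\varphi_{f_x}$ is $t$-exact; see \cite[Exercise VIII.13, Corollary 10.3.13]{KS} or \cite{Schu}. As $x$ is an isolated critical point of $f_x$, this complex is supported at $x$ in a neighborhood of $x$. Its stalk thus lies in degrees $[a,b]$, which proves the claim.

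\emph{Step 3: cutting the circle.} Choose the origin of $S^1$ at a point near which $\sE$ is locally constant, and pull $\sE$ back to $[0,1]$. Let $r_0,r_1:R\Gamma([0,1],\sE)\to\sE_0$ be the restrictions to the two endpoints. The local system $L$ is glued from the constant sheaf on $[0,1]$ by $\varpi^{\pm1}$. We may assume that the sign is such that
$$R\Gamma(S^1,\sE\otimes L)\cong C\otimes_\sO\LL,\qquad C=\Cone(r_0-\varpi r_1)[-1].$$
Indeed, the other sign is obtained by reversing the orientation of $S^1$, and Step 2 holds equally for $-\theta$. The complex $C$ is perfect over $\sO$, and
$$C\otimes_\sO\kappa\cong\Cone(r_0\otimes\kappa)[-1]=R\Gamma([0,1],\{0\};\overline\sE).$$
Filtering $[0,1]$ by intervals $[0,t]$ exhibits this complex as a finite iterated extension of complexes $\mu_s$. So it lies in degrees $[a,b]$. The minimal free complex representing $C$ is then concentrated in degrees $[a,b]$, and so is $C\otimes\LL$.
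\end{proof}

\begin{cor}\label{lattice}
If $\xi$ is non-degenerate and $\sQ\in D^b_c(G,\sO)$, then
$$H^i\big(G,\pH^j(\sQ\otimes_\sO\LL)\otimes L_\xi\big)=0\quad\text{for all }j\text{ and all }i\neq0.$$
\end{cor}

\begin{proof}
Let $\sP=\pH^j(\sQ)\in\Perv(G,\sO)$, so that $\sP\otimes\LL=\pH^j(\sQ\otimes\LL)$. The reduction $\sP\otimes\kappa$ is the cone of $\varpi$ on $\sP$, so it lies in $\pD^{[-1,0]}$. Proposition \ref{novikov} gives the vanishing for $i>0$.

Now let $\sP^+=\bD\,\pH^0(\bD\sP)$. Verdier duality commutes with extension of scalars, and it exchanges $\pD^{\leq0}$ and $\pD^{\geq0}$ over a field. Hence $\sP^+\otimes\LL\cong\sP\otimes\LL$ and $\sP^+\otimes\kappa\in\pD^{[0,1]}$. Applying Proposition \ref{novikov} to $\sP^+$ gives the vanishing for $i<0$.
\end{proof}

\begin{theorem}\label{valuation}
Let $\sF\in D^b_c(G,\sO)$ and let $\rho:\Lambda_G\to\LL^*$ be a character. Let $H$ be maximal among the subgroups with $\rho(\Lambda_H)\subset\sO^*$, and let $q:G\to G/H$ be the quotient map. Then, for all $i$,
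\begin{equation}\label{formula}
\dim_\LL H^i(G,\sF\otimes_\sO L_\rho)=\chi\big(G/H,\ \pH^iRq_*(\sF\otimes_\sO L_\rho)\big).
\end{equation}
In particular, this dimension is unchanged when $\rho$ is multiplied by a character $\sigma:\Lambda_{G/H}\to\sO^*$.
\end{theorem}

\begin{proof}
The homomorphism $v\circ\rho$ descends to $\xi:\Lambda_{G/H}\to\bZ$, which is non-degenerate by the maximality of $H$. Write $\rho=\rho_0\,\varpi^\xi$, where $\rho_0$ takes values in $\sO^*$. Let $L_{\rho_0}$ be the corresponding $\sO$-local system, and set $\sQ=Rq_*(\sF\otimes L_{\rho_0})\in D^b_c(G/H,\sO)$. Then $Rq_*(\sF\otimes L_\rho)\cong\sQ\otimes_\sO L_\xi$. By Corollary \ref{lattice}, the spectral sequence
$$E_2^{k,i}=H^k\big(G/H,\pH^i(\sQ\otimes\LL)\otimes L_\xi\big)\Longrightarrow H^{k+i}(G,\sF\otimes L_\rho)$$
is concentrated in the column $k=0$. This proves (\ref{formula}). Multiplying $\rho$ by $\sigma$ does not change $v\circ\rho$, so the same $H$ can be used. It twists the perverse sheaf in (\ref{formula}) by $L_\sigma$, which does not affect the Euler characteristic.
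\end{proof}

\section{Linearity}\label{lin}

\subsection{Jump loci}
\begin{proof}[Proof of Theorem \ref{linear}(i)]
Assume first that $R=\kk$ is an algebraically closed field, and let $V$ be an irreducible component of $\sV^i_k(G,\sF)$. Consider the subgroups $H$ such that $V$ is stable under translation by $\Char(G/H)$; the group $G$ is one of them. Since $\Lambda_H=\Lambda_G\cap\Lie H$, we have
$$\Char(G/H_1)\cdot\Char(G/H_2)=\Char\big(G/(H_1\cap H_2)^0\big).$$
So there is a smallest such subgroup, say $H_0$.

Let $\LL=\kk(V)$, and let $\rho:\Lambda_G\to\LL^*$ be the character given by the generic point of $V$. If $\rho(\Lambda_{H_0})\subset\kk^*$, then $V$ lies in one coset of $\Char(G/H_0)$, hence equals it, and we are done.

Otherwise, $\rho(\lambda)$ is a non-constant rational function for some $\lambda\in\Lambda_{H_0}$. It vanishes along a prime divisor on a normal projective model of $V$. Let $\sO\supset\kk$ be the local ring of this divisor, so that $\rho(\lambda)\notin\sO^*$. Apply Theorem \ref{valuation} to $\sF\otimes_\kk\sO$ and $\rho$, and let $H$ be the subgroup occurring there. For each $\sigma\in\Char(G/H)$ we get
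$$\dim H^i(G,\sF\otimes L_{\rho\sigma})=\dim H^i(G,\sF\otimes L_\rho)\geq k,$$
that is, $\sigma V\subset\sV^i_k(G,\sF)$. The closure of $\Char(G/H)\cdot V$ is therefore an irreducible subset of $\sV^i_k(G,\sF)$ containing $V$, so it equals $V$. By minimality, $H_0\subset H$. Then $\rho(\lambda)\in\sO^*$, a contradiction. The statement for compact supports follows by Verdier duality.

Now let $R$ be arbitrary, let $\fp$ be the generic point of a component, and let $\kk$ be an algebraic closure of $\kappa(\fp\cap R)$. Then $\fp$ is a generic point of the fiber of the jump locus over $\fp\cap R$. So it is the image of the generic point $\overline\fp$ of a component of the corresponding locus of $\sF\otimes_R\kk$. By the first case, $\overline\fp$ is generated by a maximal ideal $\overline\fq$ of $\kk[\Lambda_H]$, for some $H$. Let $\fq\subset\Gamma_H$ be the preimage of $\overline\fq$. Since $\Gamma_G$ is a Laurent polynomial ring over $\Gamma_H$, we have $\fp=\fq\,\Gamma_G$. Finally, $\kappa(\fq)\subset\kk$ is finitely generated over $\kappa(\fq\cap R)$, hence finite over it.
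\end{proof}

\subsection{Associated primes}
In this subsection $\sM$ denotes either $\sM_*$ or $\sM_!$.

\begin{lemma}\label{length}
Let $(S,\fm,\kappa)$ be a regular local ring. Let $\fp$ be a prime of $S[\Lambda_G]$ containing $\fm$, such that for no non-zero subgroup $H$ is the image of $\Lambda_H$ in $\kappa(\fp)$ algebraic over $\kappa$. Let $\sQ\in D^b_c(G,S)$ have stalk cohomology of finite length. If $\fp$ is associated to $H^i(\sM(\sQ))$, then $\fp=\fm S[\Lambda_G]$.
\end{lemma}

\begin{proof}
Let $B$ be the localization of $\kappa[\Lambda_G]$ at $\fp$, and let $\sP\in\Perv(G,\kappa)$. By Theorem \ref{GV}, Verdier duality and Theorem \ref{linear}(i), the components of $\sV^j(\sM(\sP))$, $j\neq0$, are given by linear primes of $\kappa[\Lambda_G]$ attached to non-zero subgroups. By hypothesis, $\fp$ contains none of these. So $\sM(\sP)_\fp$ is a free $B$-module placed in degree zero.

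A simple object of $\Perv(G,\kappa)$ is the intermediate extension of a simple local system, so it remains simple in $\Perv(G,S)$. The finite iterated extensions of such objects form a Serre subcategory $\mathcal A\subset\Perv(G,S)$, which contains every $\kappa$-perverse sheaf. The complexes with perverse cohomology in $\mathcal A$ form a triangulated subcategory of $D^b_c(G,S)$, which contains every $\kappa$-constructible sheaf. It also contains $\sQ$, because each cohomology sheaf of $\sQ$ is killed by a power of $\fm$.

Consequently, each $\sM(\pH^j\sQ)_\fp$ is concentrated in degree zero, where it is an iterated extension of free $B$-modules. The perverse spectral sequence then identifies $H^i(\sM(\sQ))_\fp$ with $H^0(\sM(\pH^i\sQ))_\fp$. The only possible associated prime of this module is the one generated by $\fm$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}(ii)]
Let $\fp$ be an associated prime of $H^i(\sM(\sF))$. Choose a subgroup $H$ which is maximal with the property that the image of $\Lambda_H$ in $\kappa(\fp)$ is algebraic over $\kappa(\fp\cap R)$. Set $\fq=\fp\cap\Gamma_H$, so that $\kappa(\fq)$ is finite over $\kappa(\fq\cap R)$. We show that $\fp=\fq\,\Gamma_G$.

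Let $S=(\Gamma_H)_\fq$, a regular local ring with maximal ideal $\fm$, and let $q:G\to G'=G/H$. Fix a splitting $\Lambda_G=\Lambda_H\oplus\Lambda_{G'}$. Let $\sL_S$ be the rank-one $S$-local system on $G$ given by $\Lambda_G\to\Lambda_H\to S^*$. Let $\sQ\in D^b_c(G',S)$ be $Rq_*(\sF\otimes\sL_S)$ if $\sM=\sM_*$, and $Rq_!(\sF\otimes\sL_S)$ if $\sM=\sM_!$. By the projection formula,
$$\sM(\sQ)\cong\sM(\sF)\otimes_{\Gamma_H}S$$
over $S[\Lambda_{G'}]=\Gamma_G\otimes_{\Gamma_H}S$. Thus $\fp'=\fp S[\Lambda_{G'}]$ contains $\fm$ and is associated to $H^i(\sM(\sQ))$. By the maximality of $H$, it satisfies the hypothesis of Lemma \ref{length} on $G'$.

Let $x_1,\dots,x_r$ generate $\fm$. Applying Lemma \ref{koszul} $r$ times, we find $N_1,\dots,N_r$ such that $\fp'$ is associated to $H^i(\sM(\sQ'))$, where $\sQ'$ is the tensor product of $\sQ$ with the Koszul complex of $x_1^{N_1},\dots,x_r^{N_r}$. The stalk cohomology of $\sQ'$ has finite length. Lemma \ref{length} gives $\fp'=\fm S[\Lambda_{G'}]$, that is, $\fp=\fq\,\Gamma_G$.
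\end{proof}

\section{Perverse sheaves and the propagation package}\label{perv}

In this section $\kk$ is an algebraically closed field. Once linearity is available, the arguments run parallel to those of \cite{Sch,LMW21}, with (\ref{amp}) taking the place of the decomposition and hard Lefschetz theorems.

\subsection{Two lemmas}
\begin{lemma}\label{generic}
Let $\sF\in D^b_c(G,\kk)$, and let $\fp$ be the generic point of a linear subvariety $\rho\cdot\Char(G/H)$. Then
$$\dim H^i(G,\sF\otimes L_\fp)=\chi\big(G/H,\pH^iRq_*(\sF\otimes L_\rho)\big).$$
If $\sF\in\pD^{[a,b]}$, this number is zero unless $a-\dim H\leq i\leq b+g(H)$.
\end{lemma}

\begin{proof}
The group on the left is the cohomology of $Rq_*(\sF\otimes L_\rho)$ twisted by the generic character of $G/H$. By Theorem \ref{GV}, its perverse spectral sequence is concentrated in one column. This gives the formula, and the last assertion follows from (\ref{amp}).
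\end{proof}

\begin{lemma}\label{nonzero}
If $\sF\in D^b_c(G,\kk)$ is non-zero, then $H^*(G,\sF\otimes L_\rho)\neq0$ for some $\rho\in\Char(G)$.
\end{lemma}

\begin{proof}
By duality, the lemma is equivalent to its analogue for compact supports. We use induction on $\dim G$, the case $G=0$ being trivial.

Suppose first that $G$ has a subgroup $H\neq0,G$. Choose a coset of $H$ on which $\sF$ is non-zero. By induction on this coset, and since characters of $\Lambda_H$ extend to $\Lambda_G$, there is a $\rho$ with $Rq_!(\sF\otimes L_\rho)\neq0$. The inductive hypothesis for $G/H$ then gives a twist of $\sF$ with non-zero compactly supported cohomology.

It remains to treat $\bC^*$ and simple compact tori. We claim that on such a $G$, a perverse sheaf $\sP$ with $\chi(G,\sP)=0$ is a shifted local system. On $\bC^*$ this holds because $\chi(\bC^*,\sP)$ is the total dimension of the vanishing cycles of $\sP$. On a simple compact torus we argue as in \cite{FK}. The characteristic cycle of $\sP$ is effective, its support is the microsupport of $\sP$, and by Kashiwara's index theorem its intersection number with the zero section of $T^*G=G\times(\Lie G)^\vee$ is $\chi(G,\sP)$; see \cite{Schu,MS} for arbitrary fields. We may replace the zero section by the graph of any invariant form $\omega\neq0$. Suppose that the cycle has a component $Y$ other than the zero section. The projection $Y\to(\Lie G)^\vee$ is proper, and has finite fibers away from $0$ by Lemma \ref{finite}. Since $\dim Y=\dim G$, it is surjective. So the graph of $\omega$ meets the cycle in a finite non-empty set, and $\chi(G,\sP)>0$. This proves the claim.

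Now suppose that all twists of $\sF$ are acyclic. Lemma \ref{generic} with $H=0$ gives $\chi(G,\pH^j\sF)=0$ for all $j$. By the claim, $\sF$ has locally constant cohomology sheaves. The lowest non-zero one, say in degree $t$, contains some $L_{\rho^{-1}}$, because $\Lambda_G$ is abelian and $\kk$ is algebraically closed. Then $H^t(G,\sF\otimes L_\rho)\neq0$, a contradiction.
\end{proof}

\subsection{The propagation package}
\begin{proof}[Proof of Theorem \ref{package}]
By Theorem \ref{linear}, each $\sV^i$ is a finite union of linear subvarieties. By Lemma \ref{generic},
\begin{equation}\label{range}
\rho\cdot\Char(G/H)\subset\sV^i\ \Longrightarrow\ -\dim H\leq i\leq g(H).
\end{equation}
This proves (ii), and (v) and (vi) follow. It also gives $\codim\sV^i\geq|i|$, so Lemma \ref{algebra}(i), applied to $\sM_*(\sP)$, yields the inclusions in (i). Hence $\sV^0$ is the support of $\sM_*(\sP)$, and it is non-empty by Lemma \ref{nonzero}.

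The generic point of a component $\rho\cdot\Char(G/H)$ of $\sV^0$ has height $\dim H+g(H)$, which is the length of the interval in (\ref{range}). So (iii) follows from Lemma \ref{algebra}(ii). Part (iv) follows by applying (i) and (iii) to each component of $\sV^0$.

For (vii), let $V=\rho\cdot\Char(G/H)$ be a component of $\sV^0$, let $d=\dim H$, and set
$$\sP'=\pH^{-d}Rq_*(\sP\otimes L_\rho).$$
By (iii) and Lemma \ref{generic}, $\chi(G/H,\sP')>0$. Since $q$ is a smooth fibration with connected fibers of dimension $d$, the functor $q^*[d]$ is exact and fully faithful on perverse sheaves, and the adjunction map $q^*\sP'[d]\to\sP\otimes L_\rho$ is a monomorphism \cite[4.2.5, 4.2.6]{BBD}. As $\sP$ is simple, this map is an isomorphism and $\sP'$ is simple. If $\sigma\in\Char(G)$ is non-trivial on $\Lambda_H$, then $H^*(H,L_\sigma)=0$, so $Rq_*(q^*\sP'\otimes L_\sigma)=0$. Therefore $\sV^0=V$.
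\end{proof}

\begin{proof}[Proof of Theorem \ref{char}]
Let $a$ and $b$ be the lowest and highest degrees in which $\sF$ has non-zero perverse cohomology. By Theorem \ref{linear} and Lemma \ref{generic}, for every $i$,
$$i-\codim_a\sV^i(G,\sF)\leq b,\qquad i+\codim_{sa}\sV^i(G,\sF)\geq a .$$

Let $V=\rho\cdot\Char(G/H)$ be a component of the non-empty set $\sV^0(G,\pH^b\sF)$, with generic point $\fp$. By Lemma \ref{generic}, ${}^p\tau_{<b}\sF\otimes L_\fp$ has no cohomology in degrees $\geq b+g(H)$. Hence
$$H^{b+g(H)}(G,\sF\otimes L_\fp)\cong H^{g(H)}(G,\pH^b\sF\otimes L_\fp),$$
and this is non-zero by Theorem \ref{package}(iii). So $V\subset\sV^{b+g(H)}(G,\sF)$, and the first inequality is an equality for $i=b+g(H)$.

Similarly, take $V$ to be a component of $\sV^0(G,\pH^a\sF)$. Then ${}^p\tau_{>a}\sF\otimes L_\fp$ has no cohomology in degrees $\leq a-\dim H$, so
$$H^{a-\dim H}(G,\sF\otimes L_\fp)\cong H^{-\dim H}(G,\pH^a\sF\otimes L_\fp)\neq0.$$
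The second inequality is thus an equality for $i=a-\dim H$.
\end{proof}

\section{Applications}\label{app}

\begin{proof}[Proof of Theorem \ref{manifold}]
Let $G=\Alb(X)$. The Albanese map identifies $\Lambda_G$ with $H_1(X,\bZ)$ modulo torsion (see \cite{Iit} in the quasi-projective case). So $\Hom(\pi_1(X),\kk^*)$ is a finite union of cosets $\tau\cdot\alb^*\Char(G)$. By the projection formula,
$$\sV^i_k(X,\kk)\cap\tau\cdot\alb^*\Char(G)=\tau\cdot\alb^*\sV^i_k(G,R\alb_*L_\tau).$$
By Theorem \ref{linear}(i), every component of $\sV^i_k(X,\kk)$ is a translate of a subtorus of the stated form. The locus is defined over $\bF_p$, so each component contains a character with values in $\overline\bF_p^{\,*}$. Such a character has finite order. This proves (i).

Let $n=\dim X$. Poincar\'e duality identifies $H_i(\widetilde X,\bZ)$ with
$$H_c^{2n-i}(X,\alb^*\sL_G)=H^{2n-i}\big(\sM_!(R\alb_!\bZ_X)\big),$$
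up to the involution $\lambda\mapsto\lambda^{-1}$ of $\bZ[\Lambda_G]$. This involution preserves linear primes, so (ii) follows from Theorem \ref{linear}(ii).
\end{proof}

The rational Betti numbers of congruence covers are polynomially periodic by Sarnak-Adams \cite{SA}. Their argument uses the structure of torsion points on subvarieties of a complex torus $(\bC^*)^r$. It has no analogue over $\overline\bF_p$, where every point is torsion. Theorem \ref{manifold} supplies a substitute.

\begin{cor}
Let $X$ be as in Theorem \ref{manifold}, and let $X_N\to X$ be the cover with group $H_1(X,\bZ/N)$. For each prime $p$ and each $i$, the function $N\mapsto\dim H^i(X_N,\bF_p)$ agrees with a quasi-polynomial on the positive integers prime to $p$.
\end{cor}

\begin{proof}
Take $\kk=\overline\bF_p$. For $N$ prime to $p$,
$$\dim H^i(X_N,\bF_p)=\sum_{\rho^N=1}\dim H^i(X,L_\rho)=\sum_{k\geq1}\#\{\rho\in\sV^i_k(X,\kk)\mid\rho^N=1\},$$
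and only finitely many of these loci are non-empty. By Theorem \ref{manifold} and inclusion-exclusion, the indicator function of each is an integral combination of indicator functions of torsion translates $\tau W$ of subtori. Such a translate contains $N^{\dim W}$ points killed by $N$ if $\tau^N\in W$, and none otherwise.
\end{proof}

Next, let $f:X\to G$ be a proper morphism from a connected smooth variety, or a holomorphic map from a connected compact complex manifold to a compact torus. Let $n=\dim X$, and let $r(f)=\dim(X\times_GX)-n$ be the defect of semi-smallness. For an algebraically closed field $\kk$, set
$$\sV^i(X,f)=\{\rho\in\Char(G)\mid H^i(X,f^*L_\rho)\neq0\}.$$

\begin{cor}
In every characteristic,
$$r(f)=\max_i\big(i-n-\codim_a\sV^i(X,f)\big)=\max_i\big(n-i-\codim_{sa}\sV^i(X,f)\big).$$
In particular, if $G$ is compact, then $\codim\sV^i(X,f)\geq2\big(|i-n|-r(f)\big)$ for all $i$.
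\end{cor}

\begin{proof}
Let $\sF=Rf_*\kk_X[n]$, so that $\sV^i(X,f)=\sV^{i-n}(G,\sF)$. A non-empty fiber of dimension $d$ has non-zero cohomology in degree $2d$, and none above. So the highest perverse degree of $\sF$ is
$$\max_d\big(2d+\dim\{y\in f(X)\mid\dim f^{-1}(y)=d\}\big)-n=r(f).$$
Since $\sF$ is self-dual, its lowest perverse degree is $-r(f)$. Now apply Theorem \ref{char}.
\end{proof}

\begin{ex}
For a fixed $X$ and all but finitely many $p$, the loci $\sV^i_k(X,\overline\bF_p)$ are reductions of the complex ones. The remaining primes carry new information. Let $X=C\times Y$, with $C$ a curve of genus two and $Y$ an Enriques surface. A non-trivial rank-one local system on $C$ has cohomology only in degree one, of dimension two. The group $H^3(Y,L)$ vanishes for both rank-one complex local systems $L$ on $Y$, whereas $H^3(Y,\bF_2)\neq0$. By the K\"unneth formula, $\sV^4_1(X,\bC)$ is finite, while $\sV^4_1(X,\overline\bF_2)$ is a four-dimensional torus.
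\end{ex}

\begin{thebibliography}{LMW21b}

\bibitem[Ar97]{Ara} D. Arapura, \emph{Geometry of cohomology support loci for local systems I}, J. Algebraic Geom. 6 (1997), 563--597.

\bibitem[BBD82]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100, 1982.

\bibitem[BSS18]{BSS} B. Bhatt, C. Schnell, P. Scholze, \emph{Vanishing theorems for perverse sheaves on abelian varieties, revisited}, Selecta Math. 24 (2018), 63--84.

\bibitem[BW15]{BW15} N. Budur, B. Wang, \emph{Cohomology jump loci of quasi-projective varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015), 227--236.

\bibitem[BW20]{BW20} N. Budur, B. Wang, \emph{Absolute sets and the decomposition theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020), 469--536.

\bibitem[De08]{Del} T. Delzant, \emph{Trees, valuations and the Green-Lazarsfeld set}, Geom. Funct. Anal. 18 (2008), 1236--1250.

\bibitem[DS14]{DS} G. Denham, A. Suciu, \emph{Multinets, parallel connections, and Milnor fibrations of arrangements}, Proc. London Math. Soc. 108 (2014), 1435--1470.

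\bibitem[EK21]{EK} H. Esnault, M. Kerz, \emph{\'Etale cohomology of rank one $\ell$-adic local systems in positive characteristic}, Selecta Math. 27 (2021).

\bibitem[FK00]{FK} J. Franecki, M. Kapranov, \emph{The Gauss map and a noncompact Riemann-Roch formula for constructible sheaves on semiabelian varieties}, Duke Math. J. 104 (2000), 171--180.

\bibitem[GL96]{GL} O. Gabber, F. Loeser, \emph{Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. 83 (1996), 501--606.

\bibitem[GrL91]{GrL} M. Green, R. Lazarsfeld, \emph{Higher obstructions to deforming cohomology groups of line bundles}, J. Amer. Math. Soc. 4 (1991), 87--103.

\bibitem[Ii76]{Iit} S. Iitaka, \emph{Logarithmic forms of algebraic varieties}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 23 (1976), 525--544.

\bibitem[KS90]{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[KW15]{KW} T. Kr\"amer, R. Weissauer, \emph{Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. 24 (2015), 531--568.

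\bibitem[LL21]{LL} F. Li, Y. Liu, \emph{$L^2$-type invariants and cohomology jump loci for complex smooth quasi-projective varieties}, arXiv:2110.03356.

\bibitem[Li26]{Li} N. Li, \emph{Mixed weight formal linearity and $\ell$-adic cohomology jump loci}, arXiv:2611.37184.

\bibitem[LMW17]{LMWt} Y. Liu, L. Maxim, B. Wang, \emph{Topology of subvarieties of complex semi-abelian varieties}, arXiv:1706.07491.

\bibitem[LMW18]{LMW18} Y. Liu, L. Maxim, B. Wang, \emph{Mellin transformation, propagation, and abelian duality spaces}, Adv. Math. 335 (2018), 231--260.

\bibitem[LMW19]{LMW19} Y. Liu, L. Maxim, B. Wang, \emph{Generic vanishing for semi-abelian varieties and integral Alexander modules}, Math. Z. 293 (2019); arXiv:1707.09806.

\bibitem[LMW21]{LMW21} Y. Liu, L. Maxim, B. Wang, \emph{Perverse sheaves on semi-abelian varieties}, Selecta Math. 27 (2021); arXiv:1804.05014.

\bibitem[MS22]{MS} L. Maxim, J. Sch\"urmann, \emph{Constructible sheaf complexes in complex geometry and applications}, in: Handbook of Geometry and Topology of Singularities III, Springer, 2022.

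\bibitem[PS10]{PS} S. Papadima, A. Suciu, \emph{Bieri-Neumann-Strebel-Renz invariants and homology jumping loci}, Proc. London Math. Soc. 100 (2010), 795--834.

\bibitem[RS26]{RS} A. Roy Choudhury, K. V. Shuddhodan, \emph{Artin vanishing along the $\ell$-adic tower of an abelian variety}, arXiv:2609.35404.

\bibitem[SA94]{SA} P. Sarnak, S. Adams, \emph{Betti numbers of congruence groups}, Israel J. Math. 88 (1994), 31--72.

\bibitem[Sch15]{Sch} C. Schnell, \emph{Holonomic $\mathcal D$-modules on abelian varieties}, Publ. Math. Inst. Hautes \'Etudes Sci. 121 (2015), 1--55.

\bibitem[Schu03]{Schu} J. Sch\"urmann, \emph{Topology of singular spaces and constructible sheaves}, Birkh\"auser, 2003.

\bibitem[Si93]{Sim} C. Simpson, \emph{Subspaces of moduli spaces of rank one local systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 26 (1993), 361--401.

\bibitem[Wa16]{Wa} B. Wang, \emph{Torsion points on the cohomology jump loci of compact K\"ahler manifolds}, Math. Res. Lett. 23 (2016), 545--563.

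\bibitem[We12]{Wei} R. Weissauer, \emph{Degenerate perverse sheaves on abelian varieties}, arXiv:1204.2247.

\end{thebibliography}
\end{document}
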